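\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{P_l(\mathbb{C})}
\newcommand{\HP}{P_l(\mathbb{H})}
\newcommand{\Ca}{P_2(\mathrm{Cay})}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ran}{\operatorname{ran}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Uniformly bounded eigenbases]{Uniformly bounded eigenbases on compact \\ symmetric spaces of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

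\begin{abstract}
We prove that every compact Riemannian symmetric space of rank one and dimension at least three has a uniformly bounded orthonormal basis of Laplace--Beltrami eigenfunctions. In particular, $\Sph^d$ has a uniformly bounded orthonormal basis of spherical harmonics for every $d\geq3$. Hence the existence of a bounded eigenbasis does not characterize flat manifolds, which answers a question of Toth and Zelditch. The main step is a decomposition of the eigenspaces into pieces that admit a positive majorant with explicit dependence on the degree.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a compact Riemannian symmetric space of rank one and real dimension $d\geq2$, with its normalized volume measure. These are the compact two-point homogeneous spaces classified by H.-C. Wang \cite{Wang}:
\begin{enumerate}
\item the spheres $\Sph^d$ and the real projective spaces $P_d(\R)$;
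\item the projective spaces $\CP$ and $\HP$, $l\geq2$, and the Cayley plane $\Ca$.
\end{enumerate}
We denote by $\cH_n=\cH_n(M)$, $n\geq0$, the real eigenspaces of the Laplace--Beltrami operator. Their dimensions $D_n$ grow like $n^{d-1}$, and $\cH_n$ contains unit vectors with supremum $D_n^{1/2}$. The problem we study is how small the suprema can be made by a good choice of orthonormal basis.

On a flat torus the trigonometric system is a uniformly bounded eigenbasis. J. A. Toth and S. Zelditch \cite{TZ} asked which compact manifolds have uniformly bounded eigenfunctions, and whether they must be flat. They proved flatness for quantum completely integrable Laplacians, under a boundedness hypothesis that covers the joint eigenfunctions. When eigenvalues are multiple the question has two forms, according to whether the bound is required of all normalized eigenfunctions or of one orthonormal eigenbasis. The second form has remained open for the round spheres.

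Let us recall what is known. J. M. VanderKam \cite{VanderKam} obtained logarithmic bounds for random bases on $\Sph^2$. N. Burq and G. Lebeau \cite{BL} showed that random bases of spherical harmonics on $\Sph^d$ are bounded in each $L^p$, $p<\infty$, while their suprema have order $\sqrt{\log n}$. On spheres of odd dimension one can use homogeneous holomorphic polynomials. J. Ryll and P. Wojtaszczyk \cite{RW} found a bounded sequence of them, one in each degree. J. Bourgain constructed bounded orthonormal bases of such polynomials on $\Sph^3$ \cite{Bourgain85} and on $\Sph^5$ \cite{Bourgain16}. In all odd dimensions, B. Shiffman \cite{Shiffman} obtained bounded orthonormal systems spanning a positive proportion of the holomorphic polynomials, and J. Marzo and J. Ortega-Cerd\`a \cite{MO} raised the proportion to $1-\varepsilon$. However, holomorphic polynomials account for only about $D_n^{1/2}$ of the $D_n$ dimensions. For spheres of even dimension, and for the spaces in (2), we are not aware of any earlier construction of even one bounded sequence of normalized eigenfunctions with $n\to\infty$. X. Han \cite{Han} gave such a sequence on $\Sph^2$ conditionally on the existence of certain point configurations.

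Our main results solve the problem in all dimensions $d\geq3$.

\begin{thm}[Spheres and real projective spaces]\label{Thm:spheres}
Let $M=\Sph^d$ or $P_d(\R)$, with $d\geq3$. There is a constant $C$, depending only on $d$, such that every eigenspace $\cH_n(M)$ has an orthonormal basis $f_{n,1},\dots,f_{n,D_n}$ of real functions with
$$\|f_{n,i}\|_{L^\infty(M)}\leq C,\qquad 1\leq i\leq D_n.$$
\end{thm}

\begin{thm}[The remaining projective spaces]\label{Thm:projective}
The same conclusion holds for $M=\CP$ and $M=\HP$, $l\geq2$, and for $M=\Ca$, with a constant depending only on $M$.
\end{thm}

To our knowledge these are the first closed nonflat manifolds shown to have a uniformly bounded eigenbasis. We do not settle the cases $\Sph^2$ and $P_2(\R)$, see Remark \ref{Rem:two}.

Our approach has some parallels with the work of \'O. Ciaurri, L. Roncal and P. R. Stinga \cite{CRS} on fractional integrals on the same manifolds. They use polar coordinates to split the eigenspaces into pieces governed by Jacobi polynomials with large type parameters. Their key observation is that the large parameter affects the kernel bounds only through a power of a fixed weight, such as $(\cos\frac{\theta}{2})^{2j}$. Once this power is taken into account, all the pieces have a common positive majorant, and the Marcinkiewicz--Zygmund theorem \cite{MZ} gives a bound for their square function. The resulting estimates are of $L^2$ type in the angular variable.

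To reach the supremum norm, we centre the coordinates at closed geodesics instead of a point, and we use many geodesics at once. The Jacobi description of $\cH_n$ again gives kernels in which the large parameter is the exponent of a fixed function (Lemma \ref{Lem:kernel}). From them we obtain square function estimates that are uniform in the degree (Lemma \ref{Lem:square}). The averaging over rotations behind \cite{MZ} is then used in the opposite direction, to pass from a square function to individual functions. The fractional integral estimates proved in \cite{CRS} are not needed.

To state the outcome we need some notation. Put $m=d-1$. The unoriented closed geodesics of $M$ form a compact manifold $\cG$ of dimension $2m$. We give it the distance $\varrho$ defined in \eqref{rho}, which is equivalent to any Riemannian distance. A subset of $\cG$ is \emph{$\delta$-separated} if its points are at mutual distances greater than $\delta$.

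\begin{thm}[Decomposition with uniform majorants]\label{Thm:decomposition}
Let $M$ be simply connected. There are constants $C$ and $n_0$, depending only on $M$, with the following property. For each $n\geq n_0$ there exist numbers $3\leq R_0<\dots<R_K=\sqrt n$ with $R_{k+1}=R_k^4$, sets $\Gamma_k\subset\cG$ that are $(R_k/\sqrt n)$-separated, and an orthogonal decomposition
$$\cH_n=\bigoplus_{k=0}^K\bigoplus_{\gamma\in\Gamma_k}W_{k,\gamma}.$$
The dimension $N$ of $W_{k,\gamma}$ is at most $CR_k^{34m}$. If $N\geq1$, then $W_{k,\gamma}$ has an orthonormal basis whose elements satisfy, for all $x\in M$,
\begin{equation}\label{majorant}
|f(x)|^2\leq C\,\frac{(R_k\sqrt n)^m}{N}\,\frac{(\log R_k)^{4m+1}}{R_k^{1/16}}\,
\exp\Big(-\frac{2\sqrt n\,\dist(x,\gamma)}{R_k(\log R_k)^4}\Big).
\end{equation}
\end{thm}

The gain $R_k^{-1/16}$ makes it possible to add the contributions of all the scales. Within one scale, we combine pieces whose geodesics seldom come close to one another. We say that $M$ has the \emph{packing property} if there is a constant $C$ such that, for $0<\delta\leq1$, every $\delta$-separated subset of $\cG$ can be split into at most $C\delta^{-m}$ classes, in such a way that no ball of radius $\delta$ in $M$ meets more than $C$ geodesics of one class.

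\begin{thm}\label{Thm:criterion}
If $M$ is simply connected and has the packing property, then the spaces $\cH_n(M)$ have orthonormal bases bounded by a constant independent of $n$.
\end{thm}

Several tools in the proofs are borrowed. Expansions in powers of a complex eigenfunction go back to T. O. Sherman \cite{Sherman}. Adding Gaussian beams whose tubes have bounded overlap is the idea of \cite{Han}, and mixing localized orthonormal functions by a Fourier matrix is the device of \cite{Shiffman,MO}. We also use concentration operators as in H. J. Landau \cite{Landau}, the exponential weights of J.-M. Combes and L. Thomas \cite{CT}, the symmetric orthogonalization of P.-O. L\"owdin \cite{Lowdin}, and the Haar matrices of A. M. Olevskii \cite{Olevskii}, in the manner of \cite{OP}. What we add is the iteration over scales, which exhausts the whole eigenspace, and the proof of the packing property in the absence of a Hopf fibration.

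Section \ref{Section:decomposition} contains the analysis of the eigenspaces and the proofs of Theorems \ref{Thm:decomposition} and \ref{Thm:criterion}. In Section \ref{Section:packing} we check the packing property space by space and deduce Theorems \ref{Thm:spheres} and \ref{Thm:projective}. The letters $c,C$ denote positive constants that depend only on $M$, and $a\sim b$ means $cb\leq a\leq Cb$.

\section{Decomposition of the eigenspaces}\label{Section:decomposition}

In this section $M$ is simply connected, that is, $M\neq P_d(\R)$, and its metric is scaled to have diameter $\pi$. We use the following classical facts, see \cite[Chapter~3]{Besse} and \cite{Gangolli,Helgason}. All geodesics are simple closed curves of length $2\pi$, and the injectivity radius is $\pi$. The isometry group $G$ acts transitively on the unit tangent bundle $SM$, and on the pairs of points at any given distance. The reproducing kernel of $\cH_n$ is
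\begin{equation}\label{zonal}
Z_n(x,y)=D_n\,\frac{P_n^{(\alpha,\beta)}(\cos\dist(x,y))}{P_n^{(\alpha,\beta)}(1)},\qquad D_n\sim n^m\quad(n\geq1).
\end{equation}
Here $\alpha=(d-2)/2$, and $\beta=\alpha,0,1,3$ for $\Sph^d$, $\CP$, $\HP$, $\Ca$, respectively. An element of $\cH_n$ that depends only on the distance to $y$ is a multiple of $Z_n(\cdot,y)$. The Jacobi polynomial $P_n^{(\alpha,\beta)}$ has leading coefficient $2^{-n}\binom{2n+\alpha+\beta}{n}$, and its value at $1$ is $\binom{n+\alpha}{n}$, see \cite[Chapter~IV]{Szego}.

\subsection{Gaussian beams and their kernel}

For $v\in SM$ let $\gamma_v$ be the geodesic with initial velocity $v$. By \eqref{zonal}, $Z_1$ is a nonconstant affine function of $\cos\dist$. In particular, $\cos\dist$ is smooth on $M\times M$. Since $\cos\dist(\gamma_v(s),\gamma_v(s'))=\cos(s-s')$, for integers $|j|\geq2$ we have
$$\Big\|\int_0^{2\pi}Z_1(\cdot,\gamma_v(s))e^{ijs}\,ds\Big\|_2^2
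=\int_0^{2\pi}\!\!\int_0^{2\pi}Z_1(\gamma_v(s),\gamma_v(s'))e^{ij(s-s')}\,ds\,ds'=0.$$
Therefore, for some real function $a_v$,
\begin{equation}\label{zeta}
\begin{aligned}
\cos\dist(x,\gamma_v(s))&=a_v(x)+\Re\big(\zeta_v(x)e^{-is}\big),\\
\zeta_v(x)&:=\frac1\pi\int_0^{2\pi}\cos\dist(x,\gamma_v(s))\,e^{is}\,ds.
\end{aligned}
\end{equation}
The function $\zeta_v(x)$ is smooth in $(v,x)$, and $\zeta_v$ lies in the complexification of $\cH_1$. We have $\zeta_v(\gamma_v(s))=e^{is}$ and $\zeta_{-v}=\overline{\zeta_v}$. Moving $v$ by the geodesic flow multiplies $\zeta_v$ by a constant of modulus one. The maximum over $s$ in \eqref{zeta} is $a_v+|\zeta_v|=\cos\dist(x,\gamma_v)$, and the minimum is $a_v-|\zeta_v|\geq-1$. Subtracting,
\begin{equation}\label{weight}
|\zeta_v(x)|\leq\cos^2\frac{\dist(x,\gamma_v)}{2}.
\end{equation}

The geodesic flow and the map $v\mapsto-v$ generate a free action of $O(2)$ on $SM$, with quotient $\cG$. The function $|\zeta_v|^2$ depends only on the point $\gamma_v\in\cG$, and it determines $\gamma_v$ as the set where it equals $1$. Thus $\gamma_v\mapsto|\zeta_v|^2$ is a smooth injective map of $\cG$ into a finite-dimensional subspace of $L^2(M)$. It is $G$-equivariant, so it has constant rank, and hence it is an embedding. We regard $\cG$ as a compact submanifold of that Euclidean space and put
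\begin{equation}\label{rho}
\varrho(\gamma_v,\gamma_w)=\big\||\zeta_v|^2-|\zeta_w|^2\big\|_2\leq1.
\end{equation}

For $n\geq1$ we define the real Gaussian beams
$$\phi_v=\sqrt{2A_n}\,\Re(\zeta_v^n),\qquad
A_n=\frac{D_n}{4^n}\binom{2n+\alpha+\beta}{n}\binom{n+\alpha}{n}^{-1}.$$
By Stirling's formula, $A_n\sim n^{m-\alpha-1/2}=n^{m/2}$. Let $\nu$ be the $G$-invariant measure on $SM$ of total mass $D_n$.

\begin{lem}\label{Lem:kernel}
The functions $\phi_v$ are unit vectors of $\cH_n$, and
\begin{align}
|\phi_v(x)|&\leq\sqrt{2A_n}\,\Big(\cos\frac{\dist(x,\gamma_v)}{2}\Big)^{2n},\label{K1}\\
|\langle\phi_v,\phi_w\rangle|&\leq2\Big(1-\frac{\varrho(\gamma_v,\gamma_w)^2}{8}\Big)^n,\label{K2}\\
\int_{SM}\phi_v(x)\phi_v(y)\,d\nu(v)&=Z_n(x,y).\label{K3}
\end{align}
\end{lem}

\begin{proof}
Estimate \eqref{K1} follows from \eqref{weight}. Insert \eqref{zeta} into \eqref{zonal}. Only the leading term of the Jacobi polynomial contributes to the frequency $-n$, so
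$$\frac1{2\pi}\int_0^{2\pi}Z_n(x,\gamma_w(s))e^{ins}\,ds=A_n\zeta_w(x)^n.$$
Hence $\zeta_w^n$ lies in the complexification of $\cH_n$, and for every $f$ in that space
$$A_n\langle f,\zeta_w^n\rangle=\frac1{2\pi}\int_0^{2\pi}f(\gamma_w(s))e^{-ins}\,ds.$$
By \eqref{zeta}, $s\mapsto\zeta_v(\gamma_w(s))$ is a trigonometric polynomial of degree at most one. Let $h(v,w)$ be its coefficient of $e^{is}$. Taking $f=\zeta_v^n$ we get $A_n\langle\zeta_v^n,\zeta_w^n\rangle=h(v,w)^n$, and so
$$\langle\phi_v,\phi_w\rangle=\Re\big(h(v,w)^n+h(v,-w)^n\big).$$
Since $h(v,v)=1$ and $h(v,-v)=0$, the vector $\phi_v$ has norm one. The case $n=1$ gives $\langle\zeta_v,\zeta_w\rangle=h(v,w)/A_1$ and $1/A_1=\|\zeta_v\|_2^2\leq1$. Consequently
$$\varrho(\gamma_v,\gamma_w)^2\leq4\min_{|\omega|=1}\|\zeta_v-\omega\zeta_w\|_2^2\leq8\big(1-|h(v,w)|\big).$$
The same holds with $-w$ in place of $w$, and \eqref{K2} follows.

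The left side of \eqref{K3} is $G$-invariant, so it depends only on $\dist(x,y)$. As a function of $x$ it belongs to $\cH_n$. It is therefore a constant multiple of $Z_n$, and integration over the diagonal shows that the constant is $1$.
\end{proof}

From now on we measure lengths in units of $n^{-1/2}$, and write
$$\varrho_n=\sqrt n\,\varrho,\qquad\theta_x(\gamma)=\sqrt n\,\dist(x,\gamma).$$
In the rest of this section $B(\gamma,r)$ is the closed ball of $\cG$ for $\varrho_n$. Sets and functions on $\cG$ are identified with their pullbacks to $SM$. As $\cG$ is a compact manifold of dimension $2m$ and $D_n\sim n^m$, we have
\begin{equation}\label{volume}
\nu(B(\gamma,r))\leq Cr^{2m},\qquad r>0.
\end{equation}
Moreover, a ball of radius $r$ contains at most $C(1+r/R)^{2m}$ points at mutual $\varrho_n$-distances greater than $R$.

Let $\cL$ be the real Hilbert space $L^2(SM,\nu)$. By \eqref{K3}, the map $Jf(v)=\langle f,\phi_v\rangle$ is an isometry of $\cH_n$ into $\cL$. The orthogonal projection $\Pi_0=JJ^*$ onto its range has kernel $\langle\phi_v,\phi_w\rangle$. If we set $z_x(v)=\phi_v(x)$, then
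\begin{equation}\label{evaluation}
J^*g(x)=\langle g,z_x\rangle,\qquad g\in\cL,\ x\in M.
\end{equation}
Since $\cos u\leq e^{-u^2/2}$ on $[0,\pi/2]$, Lemma \ref{Lem:kernel} gives
\begin{equation}\label{gaussian}
|z_x(v)|\leq Cn^{m/4}e^{-\theta_x(\gamma_v)^2/4},\qquad
|\Pi_0(v,w)|\leq2e^{-\varrho_n(\gamma_v,\gamma_w)^2/8}.
\end{equation}

\subsection{Two geometric lemmas}

Let $\Lambda_x\subset\cG$ be the set of geodesics through $x$. It is an orbit of the stabilizer of $x$, and a compact submanifold of dimension $m$. The sets $\Lambda_x$ are all congruent under $G$. We write $\sigma_x$ for the $m$-dimensional volume on $\Lambda_x$ induced by $\varrho_n$.

The map $SM\to\cG$ is a submersion of compact manifolds. Hence, given $v$ and $\gamma'$, there is $w$ with $\gamma_w=\gamma'$ at distance at most $C\varrho(\gamma_v,\gamma')$ from $v$. Also, parallel transport moves a tangent vector of $\gamma$ to a vector at $x$ along a path of length $O(\dist(x,\gamma))$ in $SM$. It follows that, for some $C_1\geq1$,
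\begin{equation}\label{lipschitz}
|\theta_x(\gamma)-\theta_x(\gamma')|\leq C_1\varrho_n(\gamma,\gamma'),\qquad
\varrho_n(\gamma,\Lambda_x)\leq C_1\theta_x(\gamma).
\end{equation}

The first lemma says that a thin shell contains only a small part of $\Lambda_x$.

\begin{lem}\label{Lem:shell}
There is $\rho_0>0$ such that, for $x\in M$, $\gamma_0\in\cG$ and $0<b\leq R\leq\rho_0\sqrt n$,
$$\sigma_x\big\{\gamma\in\Lambda_x:|\varrho_n(\gamma,\gamma_0)-R|\leq b\big\}\leq CR^m(b/R)^{1/2}.$$
\end{lem}

\begin{proof}
By scaling we may take $n=1$. Suppose that the set contains a point $p$. Then it lies in the intrinsic ball of $\Lambda_x$ with centre $p$ and radius $CR$. Let $\xi(u)$, $0\leq u\leq CR$, be a unit speed geodesic of $\Lambda_x$ starting at $p$, and put $F(u)=|\xi(u)-\gamma_0|^2$, computed in the ambient Euclidean space. The second fundamental form of $\Lambda_x$ is bounded uniformly in $x$, so
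$$F''(u)=2+2\langle\xi(u)-\gamma_0,\xi''(u)\rangle\geq1$$
if $\rho_0$ is small. Hence the set of $u$ with $|F(u)-R^2|\leq3Rb$ has length at most $C\sqrt{Rb}$. Integration in polar coordinates about $p$ gives the bound $CR^{m-1}\sqrt{Rb}$.
\end{proof}

The second lemma shows that, once a common power is removed, the beams close to a given geodesic vary at a rate independent of $n$ in the rescaled tube around it.

\begin{lem}\label{Lem:net}
Let $\gamma_0\in\cG$, $t\geq1$ and $0<\kappa\leq1$. There is a set $X\subset M$ of at most $C(t^2/\kappa)^{m+2}$ points with the following property. For each $x$ with $\theta_x(\gamma_0)\leq t$ there is $x'\in X$ such that
$$|\phi_v(x)-\phi_v(x')|\leq\kappa n^{m/4}\qquad\text{for all $v$ with }\gamma_v\in B(\gamma_0,t).$$
\end{lem}

\begin{proof}
Write $\gamma_0=\gamma_{v_0}$ and $\varepsilon=t/\sqrt n$. Let $e_1(s),\dots,e_m(s)$, $0\leq s\leq2\pi$, be a parallel orthonormal frame normal to $\gamma_0$. The points under consideration have the form
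$$x(s,y)=\exp_{\gamma_0(s)}\Big(\sum_iy_ie_i(s)\Big),\qquad0\leq s\leq2\pi,\quad|y|\leq\min\{\varepsilon,\pi\}.$$
Consider the smooth function $\Phi(s,y,w)=e^{-is}\zeta_w(x(s,y))$, where $w\in SM$. We have $|\Phi|\leq1$ and $\Phi(s,0,v_0)=1$.

At the points of $\gamma_0$, the gradient of $\cos\dist(\cdot,\gamma_0(s'))$ is tangent to $\gamma_0$. By \eqref{zeta} the same is true of $\zeta_{v_0}$, so $\nabla_y\Phi(s,0,v_0)=0$. Next, differentiate the identity $\zeta_w(\gamma_w(s))=e^{is}$ at $w=v_0$ in any direction, and let $Y$ be the corresponding Jacobi field. We obtain
$$\partial_w\Phi(s,0,v_0)=-i\langle Y(s),\dot\gamma_0(s)\rangle.$$
The right side is independent of $s$, because the variation is through unit speed geodesics. Thus $\partial_s\Phi$ and its first derivatives in $(y,w)$ vanish at $(s,0,v_0)$ for every $s$. By Taylor's formula and compactness,
$$|\nabla_y\Phi|\leq C\varepsilon,\qquad|\partial_s\Phi|\leq C\varepsilon^2,$$
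whenever $|y|\leq\min\{\varepsilon,\pi\}$ and $w$ is at distance $O(\varepsilon)$ from $v_0$. Since $\zeta_w^n=e^{ins}\Phi^n$ and $n\varepsilon^2=t^2$, for such $w$ we get
\begin{equation}\label{modulus}
|\zeta_w(x(s,y))^n-\zeta_w(x(s',y'))^n|\leq|e^{ins}-e^{ins'}|+Ct^2\big(|s-s'|+|y-y'|/\varepsilon\big).
\end{equation}
If $\gamma_v\in B(\gamma_0,t)$, then $\zeta_v$ is a unimodular multiple of $\zeta_w$ or of $\overline{\zeta_w}$ for one such $w$. Hence \eqref{modulus} also holds for $\zeta_v$.

The point $(e^{ins},s,y/\varepsilon)$ ranges over a bounded subset of $\Sph^1\times\R^{m+1}$. Cut this subset into $O((t^2/\kappa)^{m+2})$ parts of diameter at most $c\kappa/t^2$, and choose one pair $(s',y')$ for each part. The points $x(s',y')$ form the set $X$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:decomposition}}

Let $R_*$ be a large constant depending only on $M$. Finitely many conditions will be imposed on it, and the constants in those conditions do not depend on $R_*$. Let $n\geq R_*^2$. There is a unique $K\geq0$ for which the numbers $R_k=(\sqrt n)^{4^{k-K}}$, $0\leq k\leq K$, satisfy $R_*\leq R_0<R_*^4$. We put
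$$\ell_k=\log R_k,\qquad r_k=R_k\ell_k^2,\qquad t_k=R_k\ell_k^4.$$
We take $R_*$ so large that $R_k\leq r_k\leq R_k^{4/3}$, $t_k\leq R_k^2$ and $\ell_k^2\geq4C_1$.

\subsubsection{Construction of the subspaces}

For $k<K$ let $\Gamma_k=\{\gamma_1,\gamma_2,\dots\}$ be a maximal set with mutual $\varrho_n$-distances greater than $R=R_k$. Define the \emph{cells} of level $k$ by
$$E_j=B(\gamma_j,R-\sqrt R)\setminus\bigcup_{i<j}B(\gamma_i,R).$$
Different cells are at distance at least $\sqrt R$. The balls $B(\gamma_j,R)$ cover $\cG$. By considering the first ball that contains a given point, we see that
\begin{equation}\label{margin}
\Omega_k:=\cG\setminus\bigcup_jE_j\subset\bigcup_j\big\{\gamma:R-\sqrt R<\varrho_n(\gamma,\gamma_j)\leq R\big\}.
\end{equation}
For $k=K$ we let $\Gamma_K$ consist of one arbitrary geodesic.

\begin{lem}\label{Lem:construction}
There are orthogonal projections $\Pi_0\geq\Pi_1\geq\dots\geq\Pi_K$ on $\cL$ and an orthogonal decomposition
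$$\ran\Pi_0=\bigoplus_{k=0}^K\bigoplus_{\gamma\in\Gamma_k}V_{k,\gamma},\qquad V_{k,\gamma}\subset\ran\Pi_k,$$
such that:
\begin{enumerate}[\rm(a)]
\item $\dim V_{k,\gamma}\leq CR_k^{34m}$;
\item $\|e^{\varrho_n(\cdot,\gamma)/r_k}g\|\leq2e\|g\|$ for $g\in V_{k,\gamma}$;
\item $\|\Pi_{k+1}\one_E\|\leq R_k^{-16m}$ for every cell $E$ of level $k<K$.
\end{enumerate}
\end{lem}

\begin{proof}
For a bounded operator $T$ on $\cL$ and $r>0$ set
$$\|T\|_{(r)}=\sup_\psi\|e^{\psi/r}Te^{-\psi/r}\|,$$
where $\psi$ runs over the real $1$-Lipschitz functions on $(\cG,\varrho_n)$. This norm is submultiplicative, is invariant under taking adjoints, and dominates $\|T\|$. The three lines theorem, applied on the complexification of $\cL$ to $z\mapsto e^{z\psi/r}Te^{-z\psi/r}$, gives
\begin{equation}\label{threelines}
\|T\|_{(r')}\leq\|T\|^{1-r/r'}\|T\|_{(r)}^{r/r'}\leq\|T\|_{(r)},\qquad r'>r.
\end{equation}
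For nonempty sets $E,E'$, the choice $\psi=\varrho_n(\cdot,E')$ gives
\begin{equation}\label{offdiagonal}
\|\one_ET\one_{E'}\|\leq e^{-\varrho_n(E,E')/r}\|T\|_{(r)}.
\end{equation}

We construct the projections inductively so that
\begin{equation}\label{induction}
\|\Pi_k\|_{(R_k^{1/3})}\leq2.
\end{equation}
By \eqref{volume}, \eqref{gaussian} and Schur's test, $\|\Pi_0\|_{(1)}\leq C$. Hence \eqref{threelines} gives \eqref{induction} for $k=0$ if $R_*$ is large.

Assume \eqref{induction} for some $k<K$. Write $R=R_k$ and $\tau=R^{-32m}$, and let $E_j$ be the cells of level $k$. The operator $T_j=\one_{E_j}\Pi_k\one_{E_j}$ is a positive contraction of finite rank. Let $F_j$ be its spectral projection for the interval $[\tau,1]$, and put
$$S_j=T_j^{-1/2}F_j,\qquad F=\sum_jF_j,\qquad S=\sum_jS_j.$$
The operators $F_j$ and $S_j$ are self-adjoint, they act on $L^2(E_j)$, and $\|S_j\|\leq\tau^{-1/2}$. The cells are disjoint and have diameter at most $2R$, so $\|S\|_{(R)}\leq e^2\tau^{-1/2}$. Since $S_j\Pi_kS_j=F_j$, we have
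$$S\Pi_kS=F+\cE,\qquad\cE=\sum_{i\neq j}S_i\Pi_kS_j.$$

For distinct nonempty cells let $b_{ij}=\varrho_n(E_i,E_j)\geq\sqrt R$. By \eqref{offdiagonal} and \eqref{induction},
\begin{align*}
\|e^{\psi/R}S_i\Pi_kS_je^{-\psi/R}\|
&\leq2\tau^{-1}\exp\Big(\frac{b_{ij}+4R}{R}-\frac{b_{ij}}{R^{1/3}}\Big)\\
&\leq C\tau^{-1}e^{-R^{1/6}/4}e^{-b_{ij}/(4R)}.
\end{align*}
The centres are separated and $b_{ij}\geq\varrho_n(\gamma_i,\gamma_j)-2R$, so $\sum_je^{-b_{ij}/(4R)}\leq C$. Schur's test for block matrices now yields
$$\|\cE\|_{(R)}\leq CR^{32m}e^{-R^{1/6}/4}\leq\tfrac12,$$
if $R_*$ is large. By the binomial series, $\|(I+\cE)^{-1/2}\|_{(R)}\leq\sqrt2$. Define
$$U=\Pi_kS(I+\cE)^{-1/2}.$$
Since $F\cE=\cE F=\cE$, we have $U^*U=F$. Thus $U$ maps $\ran F$ isometrically onto $\ran U=\Pi_k(\ran F)$. We set
$$V_{k,\gamma_j}=U(\ran F_j),\qquad\Pi_{k+1}=\Pi_k-UU^*.$$
Then $\Pi_{k+1}$ is an orthogonal projection, and $\ran\Pi_k$ is the orthogonal sum of $\ran\Pi_{k+1}$ and the spaces $V_{k,\gamma_j}$.

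The bounds above give $\|U\|_{(R)}+\|\Pi_{k+1}\|_{(R)}\leq CR^{32m}$. Both operators are contractions. Hence, by \eqref{threelines},
$$\max\big\{\|U\|_{(r_k)},\|\Pi_{k+1}\|_{(r_k)}\big\}\leq(CR^{32m})^{1/\ell_k^2}\leq2,$$
if $R_*$ is large. As $r_k\leq R_{k+1}^{1/3}$, this proves \eqref{induction} for $k+1$. It also proves (b), because the elements of $\ran F_j$ are supported where $\varrho_n(\cdot,\gamma_j)\leq R\leq r_k$. For (a), note that
$$\operatorname{rank}F_j\leq\tau^{-1}\operatorname{tr}(\one_{E_j}\Pi_0\one_{E_j})=\tau^{-1}\nu(E_j)\leq CR^{34m}.$$
For (c), observe that $\Pi_{k+1}F_j=\Pi_{k+1}\Pi_kF_j=0$. Therefore
$$\|\Pi_{k+1}\one_{E_j}\|^2\leq\|\Pi_k(\one_{E_j}-F_j)\|^2=\|(\one_{E_j}-F_j)T_j(\one_{E_j}-F_j)\|\leq\tau.$$

Finally, for the only element $\gamma$ of $\Gamma_K$ we put $V_{K,\gamma}=\ran\Pi_K$. Here (a) holds because $D_n\leq CR_K^{2m}$, and (b) holds because $\varrho_n\leq\sqrt n\leq r_K$.
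\end{proof}

\subsubsection{The square function estimate}

If $\{g_i\}$ is an orthonormal basis of a subspace $V$ of $\ran\Pi_0$, then by \eqref{evaluation} the square function $(\sum_i|J^*g_i(x)|^2)^{1/2}$ is the norm of the projection of $z_x$ onto $V$. The next lemma controls its local part. The gain appears because $\Pi_k$ is concentrated on the thin set $\Omega_{k-1}$.

\begin{lem}\label{Lem:square}
For $0\leq k\leq K$, every ball $B\subset\cG$ of radius $t_k$ and every $x\in M$,
$$\|\Pi_k(\one_Bz_x)\|^2\leq Cn^{m/2}\,t_k^m\,R_k^{-1/16}.$$
\end{lem}

\begin{proof}
Write $t=t_k$. By \eqref{volume} and \eqref{gaussian}, $\|\one_Bz_x\|\leq Cn^{m/4}t^m$. This settles the case $k=0$, since $R_0<R_*^4$.

Let $k\geq1$ and $R=R_{k-1}$, so that $t\leq R^8$ and $R^{-1/4}=R_k^{-1/16}$. Let $\gamma_j$ and $E_j$ be the centres and the cells of level $k-1$, and let $\Omega=\Omega_{k-1}$. At most $Ct^{2m}$ cells meet $B$. By Lemma \ref{Lem:construction}(c) and the Cauchy--Schwarz inequality,
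$$\sum_j\|\Pi_k(\one_{B\cap E_j}z_x)\|\leq CR^{-16m}t^m\|\one_Bz_x\|\leq Cn^{m/4}.$$
Since $t^mR^{-1/4}\geq1$, this contribution is acceptable. In view of \eqref{gaussian}, it remains to prove that
\begin{equation}\label{thin}
\int_{B\cap\Omega}e^{-\theta_x^2/2}\,d\nu\leq Ct^mR^{-1/4}.
\end{equation}
The region where $\theta_x>\sqrt R$ contributes at most $Ct^{2m}e^{-R/2}\leq C$.

Let $\Sigma$ be the set of $p\in\Lambda_x$ such that $\varrho_n(p,\gamma)\leq C_1\sqrt R$ for some $\gamma\in B\cap\Omega$. Let $\Sigma_0$ be a maximal subset of $\Sigma$ with mutual $\varrho_n$-distances greater than $1$. We claim that
\begin{equation}\label{count}
\#\Sigma_0\leq Ct^mR^{-1/4}.
\end{equation}
For $R_*$ large we have $(C_1+2)\sqrt R\leq R$ and $R/\sqrt n\leq R^{-3}\leq\rho_0$. The sets $\Lambda_x\cap B(p,1/2)$, $p\in\Sigma_0$, are disjoint, and each has $\sigma_x$-measure at least $c$. By \eqref{margin}, each of them lies in a shell
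$$\big\{\gamma:|\varrho_n(\gamma,\gamma_j)-R|\leq(C_1+2)\sqrt R\big\}$$
whose centre $\gamma_j$ is within distance $2R$ of $\Lambda_x\cap2B$. Here $2B$ is the concentric ball of radius $2t$. Since $\Lambda_x$ has dimension $m$, the set $\Lambda_x\cap2B$ is covered by $C(t/R)^m$ balls of radius $R$. So at most $C(t/R)^m$ centres occur. By Lemma \ref{Lem:shell}, each shell meets $\Lambda_x$ in a set of measure at most $CR^{m-1/4}$. This proves \eqref{count}.

Now let $\gamma\in B\cap\Omega$ satisfy $\theta_x(\gamma)\leq\sqrt R$. By \eqref{lipschitz}, a point of $\Lambda_x$ nearest to $\gamma$ belongs to $\Sigma$. Hence some $p\in\Sigma_0$ satisfies
$$\varrho_n(\gamma,p)\leq C_1\theta_x(\gamma)+1\leq\theta_x(\gamma)^2/2+C.$$
Thus $e^{-\theta_x(\gamma)^2/2}\leq C\sum_{p\in\Sigma_0}e^{-\varrho_n(\gamma,p)}$. Integrating, and using \eqref{volume} and \eqref{count}, we obtain \eqref{thin}.
\end{proof}

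\subsubsection{End of the proof of Theorem \ref{Thm:decomposition}}

Set $W_{k,\gamma}=J^*V_{k,\gamma}$. Since $J^*$ maps $\ran\Pi_0$ isometrically onto $\cH_n$, only \eqref{majorant} remains to be proved. Fix $k$ and $\gamma\in\Gamma_k$ with $N=\dim V_{k,\gamma}\geq1$, and drop the index $k$ from $R_k,\ell_k,r_k,t_k$. Put
$$V=V_{k,\gamma},\qquad B=B(\gamma,t),\qquad\psi=\varrho_n(\cdot,\gamma),\qquad
a=\Big(\frac{n^{m/2}t^mR^{-1/16}}{N}\Big)^{1/2}.$$
We must find an orthonormal basis $g_1,\dots,g_N$ of $V$ such that
\begin{equation}\label{goal}
|\langle g_i,z_x\rangle|\leq C\sqrt\ell\,a\,e^{-\theta_x(\gamma)/t},\qquad x\in M.
\end{equation}
By Lemma \ref{Lem:construction}(a),
\begin{equation}\label{lower}
a\geq cn^{m/4}R^{-17m}.
\end{equation}
Also, $\|e^{-\psi/(2r)}\|\leq Cr^m$ in $\cL$, by \eqref{volume}.

Suppose first that $u=\theta_x(\gamma)\geq t$, and let $g$ be any unit vector of $V$. By \eqref{lipschitz} we have $u\leq\theta_x+C_1\psi$ on $\cG$, so $e^{-\psi/(2r)}e^{-\theta_x^2/4}\leq Ce^{-u/(2C_1r)}$. By Lemma \ref{Lem:construction}(b) and \eqref{gaussian},
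$$|\langle g,z_x\rangle|\leq2e\|e^{-\psi/r}z_x\|\leq Cn^{m/4}r^me^{-u/(2C_1r)}\leq Cn^{m/4}r^me^{-\ell^2/(4C_1)}e^{-u/t}.$$
In the last step we used $u/r=\ell^2u/t$ and $\ell^2\geq4C_1$. The factor $e^{-\ell^2/(4C_1)}$ decays faster than every power of $R$. So, by \eqref{lower}, estimate \eqref{goal} holds at these points for any basis.

Suppose now that $\theta_x(\gamma)<t$. In the same way, for every unit vector $g\in V$,
\begin{equation}\label{tail}
|\langle g,\one_{\cG\setminus B}z_x\rangle|\leq Cn^{m/4}r^me^{-\ell^2/2}\leq Ca.
\end{equation}
Apply Lemma \ref{Lem:net} with $\kappa=R^{-19m}$. We get a set $X$, independent of $x$, with $\#X\leq R^C$, such that for some $x'\in X$
\begin{equation}\label{approx}
\|\one_B(z_x-z_{x'})\|\leq C\kappa n^{m/4}t^m\leq Ca.
\end{equation}
For $x'\in X$, let $q_{x'}$ be the orthogonal projection of $\one_Bz_{x'}$ onto $V$. Since $V\subset\ran\Pi_k$, Lemma \ref{Lem:square} gives $\|q_{x'}\|\leq Ca\sqrt N$.

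Choose the basis $g_1,\dots,g_N$ at random, according to the Haar measure of the orthogonal group of $V$. Each $g_i$ is uniformly distributed on the unit sphere of $V$, so it satisfies the standard bound
$$\mathbb{P}\big\{|\langle g_i,q\rangle|>\lambda\|q\|/\sqrt N\big\}\leq2e^{-\lambda^2/2},\qquad q\in V,\ \lambda>0.$$
There are at most $R^C$ pairs $(i,x')$. Take $\lambda$ to be a sufficiently large multiple of $\sqrt\ell$. Then, with positive probability,
$$|\langle g_i,\one_Bz_{x'}\rangle|=|\langle g_i,q_{x'}\rangle|\leq C\sqrt\ell\,a\qquad\text{for all $i$ and all }x'\in X.$$
Together with \eqref{tail} and \eqref{approx}, this gives \eqref{goal} for $\theta_x(\gamma)<t$. The functions $J^*g_i$ form the required basis. \qed

\subsection{Proof of Theorem \ref{Thm:criterion}}

We need two ways of changing an orthonormal basis. The second is Olevskii's, and we include the short proof of the form that we use.

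\begin{lem}\label{Lem:mix}
Let $f_1,\dots,f_p$ be bounded real orthonormal functions.
\begin{enumerate}[\rm(a)]
\item Their span has an orthonormal basis $\{\tilde f_j\}$ with
$$\sum_j\|\tilde f_j\|_\infty^2\leq2\Big\|\sum_i|f_i|\Big\|_\infty^2.$$
\item If $\sum_i\|f_i\|_\infty^2\leq b^2p$, their span has an orthonormal basis bounded by $7b$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), apply the matrix with entries $p^{-1/2}\big(\cos\frac{2\pi ij}{p}+\sin\frac{2\pi ij}{p}\big)$, $1\leq i,j\leq p$. It is orthogonal, and its entries are at most $\sqrt{2/p}$ in absolute value.

For (b), call $f_i$ large if $\|f_i\|_\infty>2b$. For each large $f_i$ choose the integer $k_i\geq1$ with
$$\frac{\|f_i\|_\infty^2}{4b^2}\leq2^{k_i}<\frac{\|f_i\|_\infty^2}{2b^2}.$$
Then $\sum2^{k_i}\leq p$. So we can form disjoint groups, each made of one large function $f_i$ and $2^{k_i}-1$ functions that are not large.

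Label the members of such a group as $f^h$, where $h$ runs over the orthonormal Haar basis of $\R^{2^{k_i}}$ and the large function is attached to the constant vector. Replace the group by the orthonormal functions $\sum_hh(j)f^h$, $1\leq j\leq2^{k_i}$. For each $j$ and each $1\leq q\leq k_i$, exactly one nonconstant Haar vector with support of size $2^q$ is nonzero at $j$, and its value there is $\pm2^{-q/2}$. The new functions are therefore bounded by
$$2^{-k_i/2}\|f_i\|_\infty+2b\sum_{q\geq1}2^{-q/2}\leq2b(2+\sqrt2)\leq7b.$$
The functions outside the groups are left unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:criterion}]
For $n<n_0$ any orthonormal basis will do. Let $n\geq n_0$ and take the decomposition of Theorem \ref{Thm:decomposition}. Fix $k$, and write $R=R_k$, $\ell=\log R$ and $\delta=R/\sqrt n$. For $\gamma\in\Gamma_k$, let $f_{\gamma,i}$, $1\leq i\leq N_\gamma$, be the basis of $W_{k,\gamma}$ satisfying \eqref{majorant}.

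By the packing property, $\Gamma_k$ splits into at most $C\delta^{-m}$ classes. Let $\Gamma$ be one of them. For $u\geq1$, a ball of radius $u\delta$ in $M$ is covered by $Cu^d$ balls of radius $\delta$, so it meets at most $Cu^d$ geodesics of $\Gamma$. Hence
$$\sum_{\gamma\in\Gamma}\exp\Big(-\frac{\dist(x,\gamma)}{\delta\ell^4}\Big)\leq C\ell^{4d},\qquad x\in M.$$
For each $i\geq1$ consider the orthonormal family $\{f_{\gamma,i}:\gamma\in\Gamma,\ N_\gamma\geq i\}$. For its members $1/N_\gamma\leq1/i$, so \eqref{majorant} gives
$$\Big\|\sum_{\gamma\in\Gamma,\ N_\gamma\geq i}|f_{\gamma,i}|\Big\|_\infty^2\leq\frac Ci\,(R\sqrt n)^mR^{-1/16}\ell^{4m+1+8d}.$$
Apply Lemma \ref{Lem:mix}(a) to each of these families. The sum over $i\leq CR^{34m}$ costs a factor $C\ell$, and the sum over the classes costs a factor $C(\sqrt n/R)^m$. We obtain an orthonormal basis of $\bigoplus_{\gamma\in\Gamma_k}W_{k,\gamma}$ for which the sum of the squared suprema is at most
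$$Cn^mR_k^{-1/16}(\log R_k)^{12d}.$$
Since $R_k\geq3^{4^k}$, the sum of these quantities over $k$ is at most $Cn^m$. Thus $\cH_n$ has an orthonormal basis $\{f_i\}$ with $\sum_i\|f_i\|_\infty^2\leq CD_n$. Lemma \ref{Lem:mix}(b) completes the proof.
\end{proof}

\section{Packing geodesics on compact symmetric spaces of rank one}\label{Section:packing}

We now verify the packing property for $d\geq3$. Finitely many $G$-translates of any nonempty open subset of $\cG$ cover $\cG$. It is therefore enough to treat $\delta$-separated sets contained in one fixed set with nonempty interior.

\subsection{The spheres $\Sph^d$}

Here the problem reduces to a colouring of Gaussian integers. For a positive integer $L$, let $[L]$ be the set of Gaussian integers whose real and imaginary parts lie in $[0,L)$.

\begin{lem}\label{Lem:digits}
Let $m\geq2$ and $L\geq1$. The set $[L^2]^m$ can be coloured with at most $C_mL^{2m}$ colours so that, for all $s\in\R$, $y\in\R^m$ and $A\geq1$, at most $C_{m,A}$ points $\mathbf{w}$ of any one colour satisfy
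\begin{equation}\label{strip}
|\Re(e^{is}\mathbf{w})-y|\leq A.
\end{equation}
\end{lem}

\begin{proof}
For $w\in\C$ write $\pi_s(w)=\Re(e^{is}w)$. Say that a real number is \emph{located} if it is confined to a given interval whose length depends only on $A$. We use the following observation repeatedly.
\begin{quote}
$(*)$ If $p,q$ are Gaussian integers, $q-ip$ is given, and $\pi_s(p)$ and $\pi_s(q)$ are located, then there are $O_A(1)$ possibilities for $(p,q)$.
\end{quote}
Indeed, $\pi_s(ip)=\pi_s(q)-\pi_s(q-ip)$ is then located. So the real and imaginary parts of $e^{is}p$ are both located, and $p$ lies in a disc of radius $O_A(1)$.

For $m=2$, give $(w_1,w_2)$ the colour $w_2-iw_1$. There are at most $4L^4$ colours, and $(*)$ gives the conclusion.

For $m=3$, split each coordinate into two digits, $w_j=Lp_j+q_j$ with $p_j,q_j\in[L]$. Give $\mathbf{w}$ the colour
$$(p_2-ip_1,\ p_3-iq_1,\ q_3-iq_2).$$
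There are at most $(2L)^6$ colours. Fix one of them and assume \eqref{strip}. Dividing by $L$, we see that $\pi_s(p_1)$, $\pi_s(p_2)$ and $\pi_s(p_3)$ are located. We now recover the digits in three steps.
\begin{enumerate}[(i)]
\item By $(*)$ and the first entry of the colour, there are $O_A(1)$ possibilities for $(p_1,p_2)$. Fix one. Then \eqref{strip} locates $\pi_s(q_1)$ and $\pi_s(q_2)$.
\item By $(*)$ and the second entry, there are $O_A(1)$ possibilities for $(q_1,p_3)$. Fix one. Then \eqref{strip} locates $\pi_s(q_3)$.
\item By $(*)$ and the third entry, there are $O_A(1)$ possibilities for $(q_2,q_3)$.
\end{enumerate}

For general $m\geq2$, divide the coordinates into pairs and at most one triple, and take the product colouring.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:spheres} for $M=\Sph^d$]
Write $\R^{d+1}=\C\times\R^m$, where $m\geq2$. For $w\in\C^m$, let $\gamma^w$ be the great circle in the plane $\{(z,\Re(zw)):z\in\C\}$. This is a standard chart of the Grassmannian $\cG$, and it is bi-Lipschitz on bounded sets. We restrict it to the $w$ whose coordinates have real and imaginary parts in $[0,1)$.

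On these circles $|z|\geq c$. The map $(z,y)\mapsto(z/|z|,y/|z|)$ is Lipschitz on the part of $\Sph^d$ where $|z|\geq c$, and it sends $\gamma^w$ to the curve $s\mapsto(e^{is},\Re(e^{is}w))$. Hence, for each ball of radius $\delta$ in $\Sph^d$ there are $s$ and $y$ such that every $\gamma^w$ meeting the ball satisfies
$$|\Re(e^{is}w)-y|\leq C\delta.$$

Let $L=\lceil\delta^{-1/2}\rceil$, so that $\delta^{-1}\leq L^2\leq4\delta^{-1}$. To $w$ we assign the point $\mathbf{w}\in[L^2]^m$ obtained by rounding down the real and imaginary parts of $L^2w$. Each $\mathbf{w}$ comes from at most $C$ members of a $\delta$-separated family. If $\gamma^w$ meets the ball above, then $|\Re(e^{is}\mathbf{w})-L^2y|\leq C$. So the colouring of Lemma \ref{Lem:digits} splits the family into at most $C\delta^{-m}$ classes of the required kind. Thus $\Sph^d$ has the packing property, and Theorem \ref{Thm:criterion} applies.
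\end{proof}

\subsection{The real projective spaces $P_d(\R)$}

Pulling back by the covering $\Sph^d\to P_d(\R)$ identifies $\cH_n(P_d(\R))$ with the whole space $\cH_{2n}(\Sph^d)$. This identification preserves suprema and, for the normalized measures, inner products. The bases constructed on $\Sph^d$ in even degrees therefore prove the rest of Theorem \ref{Thm:spheres}.

\subsection{The spaces $\CP$, $\HP$ and $\Ca$}

Fix a geodesic $\gamma_0$. With diameter $\pi$, the Jacobi operator on the normal space of $\gamma_0$ is parallel and has the eigenvalues $1$ and $1/4$, see \cite[Chapter~3]{Besse}. For $\CP$, $\HP$ and $\Ca$, respectively, the eigenvalue $1$ has multiplicity $1$, $3$, $7$, and the eigenvalue $1/4$ has multiplicity $2l-2$, $4l-4$, $8$. So, in a suitable parallel frame, the normal Jacobi fields are exactly the fields whose components solve $y''+\omega^2y=0$. Here $\omega=1$ for an odd number of components, and $\omega=1/2$ for a positive even number of them.

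\begin{lem}\label{Lem:Jacobi}
There is an $m$-dimensional space $\mathcal{V}$ of normal Jacobi fields along $\gamma_0$ whose nonzero elements vanish nowhere.
\end{lem}

\begin{proof}
Form one triple of components with frequencies $1/2,1/2,1$. The remaining components can be divided into pairs of equal frequency. It suffices to treat each block and take the direct sum.

For a pair of frequency $\omega$, viewed as one complex component, take the fields $ae^{i\omega s}$, $a\in\C$. For the triple, viewed as $\C\times\R$, take
$$Y(s)=\big(ae^{is/2}+a_0e^{-is/2},\ \Re(ae^{is})\big),\qquad(a,a_0)\in\C\times\R.$$
If the first entry vanishes at $s$, then $ae^{is}=-a_0$, so the second entry equals $-a_0$. Hence $Y(s)=0$ forces $a_0=0$ and $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:projective}]
The tangent space of $\cG$ at $\gamma_0$ is the space of normal Jacobi fields. Choose coordinates $(a,b)\in\R^m\times\R^m$ on $\cG$, centred at $\gamma_0$, for which the $a$-directions at the origin span $\mathcal{V}$. Let $v(a,b)$ be a smooth local section of $SM\to\cG$, and consider
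$$\Psi(a,b,s)=\big(\gamma_{v(a,b)}(s),\,b\big)\in M\times\R^m,\qquad s\in\R/2\pi\mathbb{Z}.$$
Both the domain and the target have dimension $2m+1$.

Suppose that $(\dot a,\dot b,\dot s)$ is in the kernel of $d\Psi$ at $(0,0,s)$. Then $\dot b=0$. Taking normal components, we see that the field of $\mathcal{V}$ corresponding to $\dot a$ vanishes at $s$. By Lemma \ref{Lem:Jacobi}, $\dot a=0$, and then $\dot s=0$. So $\Psi$ is a local diffeomorphism along the circle $\{a=b=0\}$. It is injective on this circle, because $\gamma_0$ is simple. Hence $\Psi$ is a diffeomorphism on a neighbourhood of the circle, and its inverse is Lipschitz on compact sets. For $(a,b)$ and $(a',b')$ in a small fixed ball about the origin, and for all $s,s'$, we get
\begin{equation}\label{skew}
|a-a'|\leq C\dist\big(\gamma_{v(a,b)}(s),\gamma_{v(a',b')}(s')\big)+C|b-b'|.
\end{equation}

Take a $\delta$-separated family with coordinates in that ball. Put two geodesics in the same class when their $b$-coordinates lie in the same cube of a grid of side $\delta$. This gives at most $C\delta^{-m}$ classes. By \eqref{skew}, the members of one class that meet a given ball of radius $\delta$ in $M$ form a subset of $\cG$ of diameter at most $C\delta$. Since they are $\delta$-separated, there are at most $C$ of them. Thus $M$ has the packing property, and Theorem \ref{Thm:criterion} applies.
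\end{proof}

\begin{rem}\label{Rem:two}
The hypothesis $d\geq3$ was used only for the packing property. Theorems \ref{Thm:decomposition} and \ref{Thm:criterion} also hold for $\Sph^2$. If great circles are replaced by their poles, the packing property for $\Sph^2$ would provide about $1/\delta$ points with a bounded number of them in the $\delta$-neighbourhood of every great circle. This is the kind of configuration needed in \cite{Han}, and it is a spherical form of the occupancy problem studied by C. Demeter and R. Zhang \cite{DZ}. We do not know whether such configurations exist, or whether $\Sph^2$ has a uniformly bounded eigenbasis.
\end{rem}

\end{document}
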